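\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\cc}{\mathfrak c}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{The separable quotient problem and Erd\H os cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mazur's problem asks whether every infinite-dimensional Banach space has an infinite-dimensional separable quotient. Recently the answer was shown to be negative under the Continuum Hypothesis and positive if the continuum is real-valued measurable. We prove that the positive answer is equiconsistent with the existence of an $\w$-Erd\H os cardinal. Thus a large cardinal is necessary, but a measurable one is not. We construct an Asplund space without separable quotients whenever the continuum $\cc$ fails the free subset property. This covers all models of $\cc<\aleph_\w$, so the Proper Forcing Axiom implies a negative answer. In the other direction, the answer is positive after adding $\w$-Erd\H os many random reals. That proof rests on a transfinite version of the Josefson--Nissenzweig theorem.
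\end{abstract}
\maketitle

\section{Introduction and the main problem}

All Banach spaces are real, and a \emph{separable quotient} is always infinite-dimensional.

By the Rosenthal--Lacey theorem, $C(K)$ has a separable quotient for every infinite compact space $K$. Banakh, K\k akol and \'Sliwa \cite{BKS} studied the analogous question for the pointwise topology by means of Josefson--Nissenzweig sequences; see \cite{KK} for recent progress. Both lines of research go back to the following question, attributed to Banach and Mazur.

\begin{problem}\label{p1}
Does every infinite-dimensional Banach space have a separable quotient?
\end{problem}

We denote the affirmative answer by (SQ). Separable quotients exist for dual spaces \cite{ADK} and for spaces of density less than the bounding number $\mathfrak b$ \cite{SS}. Dodos, Lopez-Abad and Todorcevic \cite{DLT} used large cardinals to obtain a model in which they exist for all spaces of density at least $\aleph_\w$. The recent preprint \cite{O} shows that (SQ) fails under the Continuum Hypothesis and holds if $\cc$ is real-valued measurable; the counterexample is described by Argyros in \cite{A}. So (SQ) is independent of ZFC, provided that a measurable cardinal is consistent. This leaves two basic questions.

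\begin{problem}\label{p2}\
\begin{enumerate}
\item Is a large cardinal needed for the consistency of (SQ), and if so, which one?
\item Does (SQ) follow from the Proper Forcing Axiom or from Martin's Maximum, which exclude counterexamples of density $\aleph_1$?
\end{enumerate}
\end{problem}

We answer both questions. No result of \cite{O} is used in the proofs.

\section{The main results}

\begin{definition}
A cardinal $\kappa$ has the \emph{free subset property}, written $\Fr(\kappa)$, if for every map $h$ from the finite subsets of $\kappa$ to the countable subsets of $\kappa$ there is an infinite $H\subset\kappa$ such that $\gamma\notin h(a)$ for all $\gamma\in H$ and all finite $a\subset H\setminus\{\gamma\}$.
\end{definition}

A cardinal $\kappa$ is \emph{$\w$-Erd\H os} if $\kappa\to(\w)^{<\w}_2$. Such cardinals are much weaker than measurable ones and are compatible with $V=L$. We recall two facts.
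\begin{enumerate}
\item \emph{$\Fr(\kappa)$ fails for $\kappa<\aleph_\w$.} This follows from Kuratowski's free set theorem \cite{Ku}.
\item \emph{If $\Fr(\kappa)$ holds, then $\kappa$ is $\w$-Erd\H os in $L$.} Under $V=L$ this is due to Devlin and Paris \cite{De,DP}. The property $\Fr(\kappa)$ passes to $L$ by the absoluteness of well-foundedness, applied to the tree of finite free sets.
\end{enumerate}

\begin{theorem}\label{t1}
If $\Fr(\cc)$ fails, then there is an Asplund space $X$ of density $\cc$ all of whose infinite-dimensional quotients have density $\cc$. In particular, $X$ has no separable quotient.
\end{theorem}

\begin{theorem}\label{t2}
If $\kappa$ is an $\w$-Erd\H os cardinal, then \textup{(SQ)} holds after adding at least $\kappa$ random reals.
\end{theorem}

Together with the two facts, these theorems solve Problem~\ref{p2}.

\begin{corollary}
The theory $\mathrm{ZFC}+\mathrm{(SQ)}$ is consistent if and only if the theory $\mathrm{ZFC}+{}$``there is an $\w$-Erd\H os cardinal'' is consistent.
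\end{corollary}

\begin{corollary}
An infinite-dimensional Banach space without separable quotients exists under each of the following assumptions:
\begin{enumerate}
\item $\cc<\aleph_\w$;
\item the Proper Forcing Axiom or Martin's Maximum;
\item no ordinal $\le\cc$ is an $\w$-Erd\H os cardinal in $L$.
\end{enumerate}
\end{corollary}

Indeed, the axioms in (2) imply $\cc=\aleph_2$. Since the least $\w$-Erd\H os cardinal is inaccessible, the two theorems are exactly complementary in random extensions of $L$.

\begin{corollary}
After adding $\lambda$ random reals to $L$, \textup{(SQ)} holds if and only if $L$ has an $\w$-Erd\H os cardinal $\kappa\le\lambda$.
\end{corollary}

Theorem~\ref{t2} is derived from the following long version of the Josefson--Nissenzweig theorem.

\begin{theorem}\label{t3}
Let $\vartheta$ be an inaccessible cardinal. After adding any number of random reals, the following holds. If a Banach space $X$ has density at least $\vartheta$ and contains no copy of $\ell_1$, then there are norm-one functionals $g_\alpha\in X^*$, $\alpha<\vartheta$, such that for each $x\in X$ we have $g_\alpha(x)=0$ for all sufficiently large $\alpha<\vartheta$.
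\end{theorem}

The dual of the space in Theorem~\ref{t1} is a nonseparable relative of Gowers' tree space \cite{G}. Its norm uses weighted averages and coded sequences as in \cite{S,GM,AAT}, and sums over branches as in Hagler's space \cite{H}. Conditional structures on $\w_1$ and on $\w_n$ were built in \cite{ALT} and \cite{LT}. Our statement contains the counterexample of \cite{O} as the case $\cc=\aleph_1$, and we claim no priority for features that the two constructions share. The main point here is that the averages are taken over a well-founded lattice of sets, and that well-foundedness alone suffices to control this lattice in every subspace (Lemma~\ref{good}).

The use of indiscernibles to find unconditional sequences goes back to Ketonen \cite{Ke}; see also \cite{DLT}. The reflection argument for Theorem~\ref{t3} is related to work of Juh\'asz and Szentmikl\'ossy \cite{JS} and of Dow and Hart \cite{DH}.

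\section{Proof of Theorem \ref{t1}}

In this section $\Gamma$ is the ordinal $\cc$, and $\Fr(\Gamma)$ fails. The first lemma uses the familiar argument with minimal free sequences, cf.\ \cite{Ko}.

\begin{lemma}\label{sat}
There is a family of subsets of $\Gamma$, called \emph{saturated}, such that:
\begin{enumerate}
\item intersections of saturated sets, and all intervals $[0,\xi)$ with $\xi\le\Gamma$, are saturated;
\item the least saturated set $\la B\ra$ containing $B$ is countable if $B$ is finite, and in general it is the union of the sets $\la a\ra$ over finite $a\subset B$;
\item there is no sequence $(\gamma_n)_{n\in\w}$ with $\gamma_n\notin\la\{\gamma_m:m>n\}\ra$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ witness the failure of $\Fr(\Gamma)$. Well-order the finite subsets of $\Gamma$ so that $\emptyset$ comes first and sets with smaller maximum come earlier. Let $\tau(\gamma,a)$ be the first $a'$ with $\gamma\in h(a\cup a')$, or $\emptyset$ if there is none. Call $A$ saturated if
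$$\big(h(a)\cup\tau(\gamma,a)\big)\cap[0,\gamma]\subset A$$
for all $\gamma\in A$ and all finite $a\subset A$. Then (1) and (2) hold.

Call a sequence as in (3) \emph{descending}, and suppose that one exists. Recursively choose the least $\gamma_n$ such that $(\gamma_0,\dots,\gamma_n)$ begins a descending sequence. By (2), the resulting sequence is descending. It is strictly increasing, because its terms are distinct and deleting a term leaves a descending sequence.

By the choice of $h$, there are $n$ and finite sets $a\subset\{\gamma_m:m>n\}$, $a'\subset\{\gamma_m:m<n\}$ with $\gamma_n\in h(a\cup a')$. So $\tau(\gamma_n,a)$ lies below $\gamma_n$ and is contained in $\la\{\gamma_m:m\ge n\}\ra$. It is not contained in $A=\la\{\gamma_m:m>n\}\ra$, since otherwise $\gamma_n\in A$. Replacing $\gamma_n$ by an element of $\tau(\gamma_n,a)\setminus A$ gives a descending sequence, contrary to the minimality of $\gamma_n$.
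\end{proof}

By (2), the saturated sets form a closed subset of $2^\Gamma$. For each finite $a$ write $\la a\ra$ as an increasing union of finite sets $\la a\ra_p$, $p\in\w$. For a function $x$ on $\Gamma$ and $A\subset\Gamma$, let $Ax$ be the product of $x$ and the indicator of $A$. We write $x<y$ if $\supp\,x$ lies entirely below $\supp\,y$.

\medskip
\noindent\textbf{The coding.} Identify the points of $\Gamma$ with distinct infinite binary sequences. A \emph{pattern} is a function $\Gamma\to\mathbb Q$ that depends only on the first $\ell$ digits, for some $\ell$. Consider the countable tree of finite sequences whose $n$-th term ($n\ge0$) is a tuple of $n+1$ patterns. Identify it with $\w$ so that the root is $0$ and the tree order $\prec$ satisfies $i\prec j\Rightarrow i<j$.

A finite or infinite sequence $(f_0,f_1,\dots)$ of finitely supported rational functions on $\Gamma$ receives \emph{codes} $0=j_0\prec j_1\prec\cdots$ as follows. Given $j_n$, put
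$$s_n=\bigcup\big\{a\cup\la a\ra_{j_n}:a\subset\supp f_0\cup\dots\cup\supp f_n\big\}.$$
Take the least $\ell\ge n$ such that the first $\ell$ digits separate the points of the finite set $s_n$. For $i\le n$ let $\phi_i(\gamma)=f_i(\gamma')$ if $\gamma$ shares its first $\ell$ digits with some $\gamma'\in s_n$, and let $\phi_i(\gamma)=0$ otherwise. The node $j_{n+1}$ is $j_n$ followed by $(\phi_0,\dots,\phi_n)$. Thus
\begin{equation}\label{code}
\phi_i=f_i\ \text{ on } s_n\qquad(i\le n).
\end{equation}
For fixed $i$, these patterns converge pointwise to $f_i$ as $n\to\infty$. Hence an infinite sequence is determined by its codes.

For $p\in\w$ and $\beta\subset\w$ put
$$N_p(\beta)=\big\{j>p:\{i\le p:i\prec j\}=\beta\cap[0,p]\big\}.$$
The non-empty sets $N_p(\beta)$ form a finite partition $\N_p$ of $\{j:j>p\}$, and $N_{p+1}(\beta)\subset N_p(\beta)$. Comparable nodes greater than $p$ lie in the same member of $\N_p$.

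\medskip
\noindent\textbf{The norm.} Put $n_0=1$ and, for $j\ge1$,
$$m_j=2^{j+3},\qquad L_j=m_j(n_{j-1}+1),\qquad n_j=L_j^{\,j+3}.$$
Then $\sum_j1/m_j=1/8$ and $n_j/m_j\to\infty$. Let $W$ be the smallest set of finitely supported rational functions on $\Gamma$ that contains $0$ and all $\pm e^*_\gamma$ and is closed under the following two operations.
\begin{itemize}
\item[(W1)] Let $j\ge1$, let $h_1,\dots,h_{n_j}\in W$, and let $A_0,\dots,A_{n_j}$ be saturated. Put $C_l=A_l\setminus\bigcup_{l'<l}A_{l'}$. Then $\frac1{m_j}\sum_{l=1}^{n_j}C_lh_l\in W$. The set of these functionals is denoted by $W_j$.
\item[(W2)] A \emph{segment} is either a single element of some $W_j$, with \emph{weight} $j$, or a sum $\pm\sum_{i=i_0}^{i_1}Af_i$, with \emph{weights} $j_{i_0},\dots,j_{i_1}$. In the second case $A$ is saturated, $(f_0,\dots,f_{i_1})$ has codes $j_0,j_1,\dots$, and $f_i\in W_{j_i}$ for $1\le i_0\le i\le i_1$. If $p\in\w$ and, for each $N\in\N_p$, $g_N$ is zero or a segment with all weights in $N$, then the \emph{special sum} $\sum_{N\in\N_p}g_N$ belongs to $W$.
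\end{itemize}
Each weight occurs at most once in a special sum. By induction, $W$ and all $W_j$ are symmetric and invariant under restriction to saturated sets, and $\|f\|_\infty\le1$ for $f\in W$. Every segment is a special sum with $p=0$, so each element of $W$ is a special sum or $\pm e_\gamma^*$.

We regard special sums as given together with a representation. For a special sum $G$ and $J\subset\w$, let $G^J$ be the sum of its terms with weights in $J$.

Let $Z$ be the completion of $c_{00}(\Gamma)$ under $\|x\|=\sup_{f\in W}f(x)$, and put $\|x\|_j=\sup_{f\in W_j}f(x)$. Then $\|e_\gamma\|=1$, $\|x\|_j\le\|x\|_{\ell_1}/m_j$, and $\|Ax\|\le\|x\|$ for saturated $A$. For sets $C_l$ as in (W1),
\begin{equation}\label{low}
\|x\|\ge\frac1{m_j}\sum_{l=1}^{n_j}\|C_lx\|.
\end{equation}
In particular, $\|x_1+\dots+x_n\|\ge\frac1{m_j}\sum_l\|x_l\|$ if $x_1<\dots<x_n$ and $n\le n_j$.

Let $E$ be the closed linear span of the $e_\gamma^*$ in $Z^*$, and let $Q:Z^*\to Z^*/E$ be the quotient map. Call an infinite sequence $\mathbf f=(f_0,f_1,\dots)$ with codes $(j_i)$ \emph{special} if $f_i\in W_{j_i}$ for $i\ge1$ and $f_1<f_2<\cdots$. Its first term $f_0$ is arbitrary. The pointwise sum $b_{\mathbf f}=\sum_{i\ge1}f_i$ belongs to $Z^*$, since its partial sums lie in $W$.

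\begin{lemma}\label{basic}\
\begin{enumerate}
\item $Z=E^*$ canonically, and $E$ is an Asplund space.
\item $(x^*(e_\gamma))_{\gamma\in\Gamma}\in c_0(\Gamma)$ for every $x^*\in Z^*$.
\item $\|\sum_{\mathbf f\in F}\pm Qb_{\mathbf f}\|\le1$ for every finite set $F$ of special sequences.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $W\subset E$, the space $Z$ embeds isometrically into $E^*$. Write $P_\xi$ for restriction to $[0,\xi)$. Suppose that $\varphi\in E^*\setminus Z$, and take the least $\xi\le\Gamma$ with $P_\xi\varphi\notin Z$. It is a limit ordinal. The net $(P_\eta\varphi)_{\eta<\xi}$ in $Z$ is bounded, and hence Cauchy by \eqref{low}. Its limit has the same coordinates as $P_\xi\varphi$, a contradiction.

For countable $B\subset\Gamma$, the dual of $\overline{\mathrm{span}}\{e_\gamma^*:\gamma\in B\}$ is a quotient of $Z$ in which $e_\gamma$ vanishes for $\gamma\notin B$. So this dual is separable, and $E$ is Asplund.

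(2) Let $\nu(\e)=\sup_{f\in W}|\{\gamma:|f(\gamma)|>\e\}|$, so that $\nu(\e)=0$ for $\e\ge1$. Choose $t$ with $\sum_{j>t}1/m_j\le\e/2$. If $G$ is a special sum and $|G(\gamma)|>\e$, then $m_j|G^{\{j\}}(\gamma)|>4\e$ for some $j\le t$. Hence $\nu(\e)\le1+\sum_{j\le t}n_j\nu(4\e)$, and $\nu(\e)$ is finite for all $\e>0$. Now $\|\sum_{\gamma\in F}\pm e_\gamma\|\le\nu(\e)+\e|F|$ for finite $F$, which gives (2).

(3) Distinct special sequences have distinct chains of codes. For large $p$, their codes above $p$ therefore lie in distinct members of $\N_p$. Apply (W2) to the terms with weights above $p$. The remaining terms belong to $E$.
\end{proof}

A \emph{block subspace} is the linear span of nonzero finitely supported vectors $u_1<u_2<\cdots$. Its \emph{tails} are the spans of $u_t,u_{t+1},\dots$. If the $u_k$ are normalized, their coefficient functionals have norm at most $2$.

A seminorm $\rho\le\|\cdot\|$ is \emph{singular} on a block subspace $U$ if it is not equivalent to the norm on any block subspace of $U$. In that case, choosing normalized blocks with $\rho(u_k)\le\e2^{-k-1}$, we find inside every block subspace of $U$ a further one on which $\rho\le\e\|\cdot\|$. By repetition, the same holds for finitely many singular seminorms simultaneously.

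\begin{definition}
A block subspace $U$ is \emph{good} if for every $\e>0$ it has a tail in which
\begin{equation}\label{G}
x<y,\quad A\text{ saturated},\quad\supp\,x\not\subset A\quad\Longrightarrow\quad\|Ay\|\le\e\|y\|.
\end{equation}
\end{definition}

\begin{lemma}\label{good}
For every infinite-dimensional closed subspace $Y\subset Z$ there are a saturated set $A$ and a good block subspace $U$ supported in $A$ with the following property. For every bounded block sequence $(x_i)$ in $U$ there is a bounded sequence $(y_i)$ in $Y$ with $\|Ay_i-x_i\|\to0$.
\end{lemma}

\begin{proof}
(I) Let $\xi\le\Gamma$ be the least ordinal such that $P_\xi$ is not strictly singular on $Y$. It is a limit ordinal. Take an infinite-dimensional $Y_0\subset Y$ on which $P_\xi$ is bounded below. No $P_\eta$ with $\eta<\xi$ is bounded below on $Y_0$. So we can choose $v_k\in Y_0$ and a normalized block sequence $(u^0_k)$ supported in $[0,\xi)$ with $\|P_\xi v_k-u^0_k\|\le2^{-k}$.

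Let $U_0$ be the span of the $u_k^0$. The linear map $u^0_k\mapsto v_k$ sends every bounded block sequence $(x_i)$ in $U_0$ to a bounded sequence $(y_i)$ with $\|P_\xi y_i-x_i\|\to0$. It therefore suffices to find a saturated $A$ and a block subspace $U_1\subset U_0$ such that $x\mapsto Ax$ is bounded below on $U_1$ and $AU_1$ is good. The set $A\cap[0,\xi)$ and the space $U=AU_1$ are then as required.

\smallskip
(II) For a finite sequence $\sigma=(\gamma_1,\dots,\gamma_n)$ let $\K(\sigma)$ be the compact family of saturated sets $A$ with
$$\gamma_i\notin\la A\cup\{\gamma_{i+1},\dots,\gamma_n\}\ra\qquad(i\le n).$$
Put $\rho_\sigma(x)=\sup_{A\in\K(\sigma)}\|Ax\|$, where $\sup\emptyset=0$. For the empty sequence this is the norm. By Lemma~\ref{sat}(3), there is $\sigma$ such that $\rho_\sigma$ is not singular on $U_0$, but $\rho_{\sigma\gamma}$ is singular on $U_0$ for every one-term extension $\sigma\gamma$. Write $\K=\K(\sigma)$. Shrinking $U_0$, assume that $\rho_\sigma\ge c\|\cdot\|$ on $U_0$ for some $c>0$. Directly from the definition,
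\begin{equation}\label{meet}
A\in\K,\quad A'\text{ saturated},\quad\gamma\in A\setminus A'\quad\Longrightarrow\quad A\cap A'\in\K(\sigma\gamma).
\end{equation}

Suppose that, for some $A\in\K$, the map $x\mapsto Ax$ is bounded below on a block subspace of $U_0$. In that subspace choose $w_1<w_2<\cdots$ with $\|Aw_k\|=1$ and $\rho_{\sigma\gamma}(w_k)\le2^{-k}$ for all $\gamma\in\bigcup_{l<k}\supp\,w_l$. If $l<k$ and a saturated $A'$ does not contain $\supp(Aw_l)$, then $\|A'Aw_k\|\le2^{-k}$ by \eqref{meet}. So the vectors $Aw_k$ span a good subspace, and we are done.

\smallskip
(III) It remains to exclude the possibility that $x\mapsto\|Ax\|$ is singular on $U_0$ for every $A\in\K$. Assume this and fix $\e>0$. We prove by induction on $n$:

\smallskip
\noindent\emph{Every block subspace $V\subset U_0$ contains normalized $x_1<\dots<x_n$ such that each $A\in\K$ satisfies $\|Ax_i\|\ge\e$ for at most one $i$.}
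\smallskip

The case $n=1$ is trivial. For the inductive step, let $S$ be the countable union of the supports of the vectors in $U_0$. Choose a normalized block sequence $(w_k)$ in $V$ with $\rho_{\sigma\gamma}(w_k)\to0$ for all $\gamma\in S$. Put $\K_k=\{A\in\K:\|Aw_k\|\ge\e\}$ and fix a free ultrafilter $\U$ on $\w$. Let $\mathcal L$ consist of those $A\in\K$ each of whose neighbourhoods in $2^\Gamma$ meets $\K_k$ for $\U$-almost all $k$.

The members of $\mathcal L$ have only finitely many traces on $S$. Otherwise take $j$ with $n_j\e>m_j$, and a finite $F\subset S$ on which they have at least $n_j$ traces. For infinitely many $k$ there are then $A_1,\dots,A_{n_j}\in\K_k$ with distinct traces on $F$. By \eqref{meet},
$$\|(A_l\cap A_{l'})w_k\|\le\eta_k:=\max_{\gamma\in F}\rho_{\sigma\gamma}(w_k)\qquad(l\ne l').$$
With $A_0=\emptyset$, inclusion--exclusion gives $\|C_lw_k\|\ge\e-2^{n_j}\eta_k$. Since $\eta_k\to0$, this contradicts \eqref{low}.

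Consequently $V$ has a block subspace on which $\|Ax\|\le\frac\e2\|x\|$ for all $A\in\mathcal L$. Choose $x_1,\dots,x_n$ in it by the inductive hypothesis, and let $F'$ be the union of their supports. By compactness of $\K$, for $\U$-almost all $k$ every member of $\K_k$ has the same trace on $F'$ as some member of $\mathcal L$. For such a $k$ with $w_k>x_n$, the vector $x_{n+1}=w_k$ completes the induction.

Finally, take $j$ with $cn_j>2m_j$, and apply the statement with $n=n_j$ and $\e=1/n_j$. We obtain
$$cn_j/m_j\le c\Big\|\sum_ix_i\Big\|\le\rho_\sigma\Big(\sum_ix_i\Big)\le2,$$
a contradiction.
\end{proof}

In the next three lemmas $U$ is a good block subspace.

\begin{lemma}\label{avg}
For every $j$ there is a tail of $U$ in which
\begin{equation}\label{K1}
\|y_1+\dots+y_L\|_i\le\frac{3L}{m_i}\max_s\|y_s\|
\end{equation}
whenever $1\le i<j$, $L\ge L_j$ and $y_1<\dots<y_L$. Moreover, every tail of $U$ contains a normalized $x$ with $\|x\|_i\le6/m_i$ for all $i<j$.
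\end{lemma}

\begin{proof}
Take a tail satisfying \eqref{G} with $\e=2^{-n_j}$, and assume that $\max_s\|y_s\|=1$. Let $f\in W_i$ be formed from $A_0,\dots,A_{n_i}$. For each $l$, call the first $s$ with $\supp\,y_s\not\subset A_l$ \emph{critical}. There are at most $n_i+1\le L/m_i$ critical indices, and $|f(y_s)|\le1$ for each of them.

Let $s$ be non-critical. Each $A_l$ either contains $\supp\,y_s$ or satisfies $\|A_ly_s\|\le\e$. Let $l_0$ be the first $l$ of the former kind, or $\infty$ if there is none. For $l<l_0$ we have $\|C_ly_s\|\le2^l\e$. If $l_0<\infty$, then $C_{l_0}y_s=y_s-\sum_{l<l_0}C_ly_s$ and $C_ly_s=0$ for $l>l_0$. Hence $\sum_l\|C_ly_s\|\le1+2^{n_i+1}\e\le2$, so $|f(y_s)|\le2/m_i$. This proves \eqref{K1}.

For the second assertion it suffices to find, in any given tail, $y_1<\dots<y_L$ with $L=L_j$ and $\|\sum y_s\|>\frac L2\max\|y_s\|$. If there were none, a sum of $L^{t+4}$ successive normalized vectors in that tail would have norm at most $(L/2)^{t+4}$. For $t$ so large that $L^{t+4}\le n_t$, its norm is at least $L^{t+4}/2^{t+3}$ by \eqref{low}, a contradiction.
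\end{proof}

Using Lemma~\ref{avg}, choose alternately normalized vectors $x_1<x_2<\cdots$ in $U$ and integers $p_0<p_1<\cdots$ such that
\begin{itemize}
\item[(R1)] $\|x_k\|_i\le6/m_i$ for $i\le p_{k-1}$;
\item[(R2)] $\sum_{i>p_k}\|x_k\|_i\le2^{-k}$;
\item[(R3)] $\la a\ra\cap\supp\,x_l\subset\la a\ra_{p_k}$ for all $l<k$ and $a\subset\supp\,x_k$.
\end{itemize}
Let $J_k$ be the integer interval $(p_{k-1},p_k]$.

\begin{lemma}\label{K2}
For every $\delta>0$ there is an infinite $M\subset\w$ such that, for all $k_1<k_1'<\dots<k_n<k_n'$ in $M$ and every special sum $G$,
$$\sum_{i=1}^n\big|G^{J_{k_i}}(x_{k_i})-G^{J_{k'_i}}(x_{k'_i})\big|\le14+3\delta n.$$
\end{lemma}

\begin{proof}
(I) Let $c_k(N)$ be the supremum of $|g(x_k)|$ over segments $g$ with all weights in $N\cap J_k$, or $0$ if there are none. Choose an infinite $M$ along which $c(N)=\lim_kc_k(N)$ exists for every $N\in\bigcup_p\N_p$, and put $c(\emptyset)=0$. By (W2), $\sum_{N\in\N_p}c(N)\le1$. The weights of a segment form a chain, so for $N\in\N_p$,
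$$c(N)=\max\{c(N'):N'\in\N_{p+1},\ N'\subset N\}.$$
For $\beta\subset\w$ put $c_\beta=\inf_pc(N_p(\beta))$. Then $\sum_\beta c_\beta\le1$, and each $N\in\N_p$ with $c(N)>0$ equals $N_p(\beta)$ for some $\beta$ with $c_\beta=c(N)$. If $c_\beta>0$, then $\beta$ is a $\prec$-chain closed under predecessors.

Fix a finite set $B$ of chains with $c_\beta>0$ such that $\sum_{\beta\notin B}c_\beta<\delta$. Put $\delta'=\delta/(1+|B|)$. For every $p$, the sum of $c(N)$ over those $N\in\N_p$ that are not of the form $N_p(\beta)$, $\beta\in B$, is less than $\delta$. We can therefore thin out $M$ and choose integers $d_k\le p_{k-1}$, $k\in M$, so that the following hold, where $N_k^\beta=N_{d_k}(\beta)$.
\begin{itemize}
\item[(a)] The sets $N_k^\beta$, $\beta\in B$, are distinct, and $c_k(N_k^\beta)\le2c_\beta$. The sum of $c_k(N)$ over the other $N\in\N_{d_k}$ is less than $\delta$.
\item[(b)] Each finite $\beta\in B$ lies below $d_k$. If $l<k$ are in $M$, then $p_l<d_k$, and $(p_l,d_k]$ contains at least two elements of each infinite $\beta\in B$.
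\item[(c)] All $x_k$, $k\in M$, lie in a tail satisfying \eqref{G} with $\e=\delta'/2$.
\end{itemize}
To arrange this, at each step choose first $d_k$ and then $k$ large enough.

Let $\beta\in B$ be infinite, and let $t_k$ be its second element above $p_k$. Let $j_0\prec\dots\prec j_r$ be the predecessors of $t_k$, and let $(\phi_0,\dots,\phi_r)$ be the last term of $t_k$. Thus $j_r>p_k$. For $l<k$ put
$$v_\beta(l,k)=\sum_{i:\,j_i\in J_l}\phi_i(x_l).$$
By Ramsey's theorem we may also assume:
\begin{itemize}
\item[(d)] For each infinite $\beta\in B$, those numbers $v_\beta(l,k)$, with $l<k$ in $M$, that lie in $[-1,1]$ differ from one another by at most $\delta'$.
\end{itemize}

\smallskip
(II) Fix $\beta\in B$ and a segment $g$. For $k\in M$ write $g[\beta,k]=g^{J_k\cap N_k^\beta}(x_k)$. By (a), $|g[\beta,k]|\le2c_\beta$. We claim that
\begin{equation}\label{three}
|g[\beta,k_i]-g[\beta,k_i']|\le\delta'\quad\text{for all but at most three }i.
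\end{equation}
Say that $g$ \emph{meets} $k\in M$ if it has a weight in $J_k\cap N_k^\beta$. The claim is clear if $g$ meets at most one index. By (b), this is so whenever $\beta$ is finite.

Thus let $\beta$ be infinite, let $g=\pm\sum_{i=i_0}^{i_1}Af_i$, and let $k^-<k^+$ be the first and last indices that $g$ meets. The codes of $(f_i)$ that are at most $d_{k^+}$ are exactly the elements of $\beta\cap[0,d_{k^+}]$. Hence, for $l\in M$ with $k^-<l<k^+$,
$$g[\beta,l]=g^{J_l}(x_l)=\pm\sum_{i:\,j_i\in J_l}f_i(Ax_l).$$
If all these numbers have modulus at most $\delta'/2$, then \eqref{three} follows. Otherwise let $k$ be the last index in $M\cap(k^-,k^+)$ with $|g[\beta,k]|>\delta'/2$, and put
$$a=A\cap\supp\,x_k\cap\bigcup_{i:\,j_i\in J_k}\supp f_i.$$
We have $g[\beta,k]=g^{J_k}(\la a\ra x_k)$, so $\|\la a\ra x_k\|>\delta'/2$.

Let $l\in M\cap(k^-,k)$. By (c), $\supp\,x_l\subset\la a\ra\subset A$. By (b), $t_k\le d_{k^+}$, so $t_k$ is the code $j_{r+1}$ of our sequence. Since $j_r>p_k$, condition (R3) gives
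$$\supp\,x_l\subset\la a\ra_{p_k}\subset\la a\ra_{j_r}\subset s_r.$$
Now \eqref{code} yields $g[\beta,l]=\pm v_\beta(l,k)$, with the sign of $g$, and this number lies in $[-1,1]$. By (d), the inequality in \eqref{three} can therefore fail only if $[k_i,k_i']$ contains one of $k^-,k,k^+$. The claim is proved.

\smallskip
(III) Let $G=\sum_{N\in\N_p}g_N$. At most one $k\in M$ satisfies $d_k<p<p_k$. For every other $k\in M$,
$$\Big|G^{J_k}(x_k)-\sum_{\beta\in B}g_{N_p(\beta)}[\beta,k]\Big|\le\delta,$$
where $g_\emptyset=0$. Indeed, if $p\ge p_k$, all terms vanish. If $p\le d_k$, each member of $\N_{d_k}$ contains weights of at most one $g_N$, and (a) applies.

The pair containing the exceptional index contributes at most $2$ to the sum in the lemma. By \eqref{three}, the other pairs contribute at most
$$2\delta n+\sum_{\beta\in B}(12c_\beta+\delta'n)\le12+3\delta n.\qedhere$$
\end{proof}

\begin{lemma}\label{exact}
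For every $j\ge1$, every tail of $U$ contains a vector $x$ with $\|x\|\le52$ for which some $f\in W_j$, supported in $[\min\supp\,x,\max\supp\,x]$, satisfies $f(x)\ge1/2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{K2} with $\delta=1/m_j$. After discarding finitely many elements of $M$, we may assume that for all $k\in M$ we have $p_{k-1}\ge j$ and $2^{-k}\le1/m_j$, and that $x_k$ lies both in the given tail and in the tail from Lemma~\ref{avg}. Take $k_1<k_1'<\dots<k_{n_j}<k'_{n_j}$ in $M$. Put $z_i=x_{k_i}-x_{k_i'}$ and $z_F=\sum_{i\in F}z_i$. Then $1\le\|z_i\|\le2$.

For a special sum $G$ and $k\in M$, conditions (R1) and (R2) give
$$|G^{[j,\infty)}(x_k)-G^{J_k}(x_k)|\le13/m_j.$$
Together with Lemma~\ref{K2}, this implies that for all $F\subset\{1,\dots,n_j\}$,
$$\|z_F\|\le14+\frac{29|F|}{m_j}+\sum_{i<j}\|z_F\|_i.$$
Let $\theta_r$ be the maximum of $\|z_F\|/|F|$ over intervals $F$ of length $L_j^r$, where $0\le r\le j+3$. Splitting an interval into $L_j$ equal parts and using \eqref{K1}, we get
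$$\theta_{r+1}\le14L_j^{-r-1}+\frac{29}{m_j}+\frac38\theta_r.$$
Since $\theta_0\le2$ and $L_j\ge32$, induction gives $\theta_r\le4\cdot2^{-r}+48/m_j$. Thus $\theta_{j+3}\le52/m_j$, and $x=\frac{m_j}{n_j}\sum_iz_i$ has norm at most $52$.

To obtain $f$, choose $h_l\in W$ with $h_l(z_l)\ge1/2$, and apply (W1) with $A_0=[0,\min\supp\,z_1)$ and $A_l=[0,\max\supp\,z_l]$.
\end{proof}

We now obtain $X$ as a second predual of $Z$.

\begin{proof}[Proof of Theorem \ref{t1}]
There are at most $\cc$ special sequences. Fix an injection $\mathbf f\mapsto\gamma_{\mathbf f}$ from them into $\Gamma$. By Lemma~\ref{basic}(2) and (3), the formula
$$Tx^*=\sum_{\mathbf f}x^*(e_{\gamma_{\mathbf f}})\,Qb_{\mathbf f}$$
defines an operator $T:Z^*\to Z^*/E$ of norm at most $1$. For $\mu\in E^\perp=(Z^*/E)^*$ we have $\sum_{\mathbf f}|\mu(b_{\mathbf f})|\le\|\mu\|$, and so
$$T^*\mu=\sum_{\mathbf f}\mu(b_{\mathbf f})\,e_{\gamma_{\mathbf f}}\in Z.$$
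Put
$$X=\ker\big(Q-\tfrac12T\big)\subset Z^*.$$
The operator $Q-\frac12T$ is onto, because $Q$ is a quotient map and $\|T\|\le1$. Hence $X^\perp=\{\mu-\frac12T^*\mu:\mu\in E^\perp\}$. By Lemma~\ref{basic}(1), $Z^{**}=Z\oplus E^\perp$. It follows that $Z^{**}=Z\oplus X^\perp$, so the natural map $Z\to X^*$ is an isomorphism.

A space is Asplund exactly when its dual has the Radon--Nikod\'ym property. Since $X^*\cong E^*$, the space $X$ is Asplund. Its quotients are then Asplund as well, and each of them has the same density as its dual. As $Z$ has density $\cc$, it remains to show that every infinite-dimensional $\sigma(Z,X)$-closed subspace $Y\subset Z$ has norm density $\cc$.

Suppose not. Then the union $S$ of the supports of the elements of $Y$ has cardinality less than $\cc$. Take $A$ and $U$ from Lemma~\ref{good}. Starting from any $f_0$, apply Lemma~\ref{exact} repeatedly with $j=j_1,j_2,\dots$, restricting the functionals to $A$. We obtain a special sequence $\mathbf f$ and a bounded block sequence $(x_i)$ in $U$ with
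$$b_{\mathbf f}=Ab_{\mathbf f},\qquad b_{\mathbf f}(x_i)=f_i(x_i)\ge1/2.$$
There are $\cc$ choices for $f_0$, so we can arrange that $\gamma_{\mathbf f}\notin S$.

Choose a bounded sequence $(y_i)$ in $Y$ with $\|Ay_i-x_i\|\to0$. Write its weak$^*$ limit in $Z^{**}$ along a free ultrafilter as $z+\mu$, where $z\in Z$ and $\mu\in E^\perp$. Then $z$ is the coordinatewise limit of the $y_i$ along this ultrafilter, so $z(\gamma_{\mathbf f})=0$ and $Az=0$. Therefore $b_{\mathbf f}(z)=0$ and $\mu(b_{\mathbf f})\ge1/2$.

On $X$ the functionals $z+\mu$ and $y=z+\frac12T^*\mu$ coincide. Thus $y\in Z$ is a $\sigma(Z,X)$-cluster point of $(y_i)$, and $y\in Y$. But $y(\gamma_{\mathbf f})=\frac12\mu(b_{\mathbf f})\ne0$, contrary to $\gamma_{\mathbf f}\notin S$.
\end{proof}

\section{Proof of Theorem \ref{t3}}

A transfinite sequence in a topological space is \emph{free} if each initial segment and the complementary final segment have disjoint closures. We use two known results.
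\begin{itemize}
\item \cite{JS} If $\vartheta$ is regular and uncountable and a compact space contains a free sequence of length $\vartheta$, then it contains a convergent free sequence of length $\vartheta$.
\item \cite{R} Let $(x^i)$ be a bounded sequence in $X$ and let $a<b$. Suppose that for all disjoint finite sets $I_1,I_2$ of indices there is $f\in B_{X^*}$ with $f(x^i)<a$ on $I_1$ and $f(x^i)>b$ on $I_2$. Then $(x^i)$ is equivalent to the basis of $\ell_1$.
\end{itemize}

Let $V$ be the ground model, let $\mathbb B$ be the measure algebra of $2^\lambda$, and let $G\in2^\lambda$ denote the generic point. Every name for a real is represented by a Borel function of countably many coordinates of $G$. We may assume that the hypotheses on $X$ are forced by the largest condition: on the complement of their Boolean value, let the name $\dot X$ denote $\ell_2(\vartheta)$.

\smallskip
(I) Work first in $V[G]$. If the weak$^*$ compact ball $B_{X^*}$ contains a free sequence of length $\vartheta$, it contains a sequence of distinct points $u_\alpha\ne u$, $\alpha<\vartheta$, converging to some $u$. Since $\vartheta$ has uncountable cofinality, the normalized differences $u_\alpha-u$ satisfy the conclusion.

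If there is no such free sequence, then the following holds.
\begin{itemize}
\item[$(*)$] For every sequence $(u_\eta)_{\eta<\vartheta}$ in $B_{X^*}$ there is $\delta<\vartheta$ such that the weak$^*$ closure of $\{u_\eta:\eta<\delta\}$ meets the weak$^*$ closure of $\{u_\eta:\eta\ge\delta'\}$ for all $\delta'<\vartheta$.
\end{itemize}
Indeed, a sequence violating $(*)$ has a free subsequence of length $\vartheta$, by an immediate recursion.

\smallskip
(II) In $V$, take a large regular $\chi$ and an elementary submodel $M\prec H_\chi$ of cardinality $\vartheta$ that contains $\vartheta,\lambda,\mathbb B,\dot X$ and is closed under sequences of length less than $\vartheta$. Then $M[G]\prec H_\chi[G]$. List the names in $M$ for elements of $\dot X$ as $(\dot x_\zeta)_{\zeta<\vartheta}$. For each $\alpha<\vartheta$ choose a name $\dot f_\alpha\in M$ for a norm-one functional vanishing on all $\dot x_\zeta$, $\zeta<\alpha$. This is possible because the density is at least $\vartheta$.

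We show that, when $(*)$ holds, $(f_\alpha)$ is the required sequence. Suppose to the contrary that a condition $p$ forces $(*)$, and forces that $\dot f_\alpha(\dot x)\ne0$ for cofinally many $\alpha$. Here $\dot x$ is a name for an element of $B_X$.

Consider the cofinally many $\alpha$ for which some extension of $p$ forces $\dot f_\alpha(\dot x)\ne0$. For each of them, choose a countable set of coordinates on which both $p$ and $\dot f_\alpha(\dot x)$ depend. Since $\vartheta$ is inaccessible, there is a cofinal set $T\in V$ of such $\alpha$ for which these sets form a $\Delta$-system, with root $R$. Split the $\alpha$-th petal into its parts $P_\alpha\subset M$ and $Q_\alpha$ disjoint from $M$, and enumerate both parts. There are fewer than $\vartheta$ Borel functions. After thinning $T$, a single Borel function $\Phi$ with values in $[-1,1]$ therefore satisfies
$$f_\alpha(x)=\Phi(t,r_\alpha,q_\alpha)\qquad(\alpha\in T),$$
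where $t,r_\alpha,q_\alpha$ are the restrictions of $G$ to $R,P_\alpha,Q_\alpha$, read through the enumerations. The condition $p$ depends only on $t$, and $\Phi$ is not almost everywhere zero for $t\in p$.

\smallskip
(III) We claim that, up to a null set, $\Phi$ does not depend on its last variable. Otherwise there are rationals $a<b$ for which the following set has positive measure:
$$D=\big\{(t,r):\{q:\Phi(t,r,q)<a\}\text{ and }\{q:\Phi(t,r,q)>b\}\text{ are non-null}\big\}.$$
Write $t=(t_0,t_1)$ according to the partition of $R$ into $R\cap M$ and $R\setminus M$. Fix a countably infinite $T_0\subset T$. The objects $\Phi$, $R\cap M$ and $(\dot f_\alpha,P_\alpha)_{\alpha\in T_0}$ belong to $M$, while $R\setminus M$ and the sets $Q_\alpha$ avoid every countable set in $M$.

By elementarity, we can therefore choose in $M$, successively for $i\in\w$, a name $\dot x^i$ for an element of $B_X$ and copies of $R\setminus M$ and of the $Q_\alpha$, $\alpha\in T_0$, that avoid all coordinates used before and satisfy the same equations. This gives
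$$f_\alpha(x^i)=\Phi(t_0,t_1^i,r_\alpha,q_\alpha^i)\qquad(i\in\w,\ \alpha\in T_0),$$
where the variables $t_0,t_1^i,r_\alpha,q_\alpha^i$ are independent.

Take a generic for which the section $D_{t_0}$ is non-null. The map $t_1\mapsto D_{t_0,t_1}$ takes values in a separable measure algebra, and the support of its distribution contains a nonzero element $D^*$. Infinitely many of the sets $D_{t_0,t_1^i}$ lie in each neighbourhood of $D^*$. So in $V[t_0,(t_1^i)_i]$ there is an infinite $I\subset\w$ such that $\bigcap_{i\in I}D_{t_0,t_1^i}$ has positive measure.

The variables $(r_\alpha,(q_\alpha^i)_i)$, $\alpha\in T_0$, are independent, identically distributed, and random over this model. Hence, for any disjoint finite $I_1,I_2\subset I$, some $\alpha\in T_0$ satisfies $f_\alpha(x^i)<a$ on $I_1$ and $f_\alpha(x^i)>b$ on $I_2$. Thus $X$ contains $\ell_1$, a contradiction. From now on we write $\Phi(t,r)$.

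\smallskip
(IV) Take a generic below $p$ for which $\Phi(t,\cdot)$ is not almost everywhere zero. Choose a clopen set $O$ with $c=\int_O\Phi(t,r)\,dr\ne0$. In $V$, choose distinct ordinals $\alpha(\eta,i)\in T$, for $\eta<\vartheta$ and $i\in\w$, with $\alpha(\eta,i)>\eta$. Fix a free ultrafilter $\U\in M[G]$ on $\w$, and define the weak$^*$ limits
$$u_\eta=\lim_{n\to\U}\frac1n\sum_{i<n}1_O(r_{\alpha(\eta,i)})\,f_{\alpha(\eta,i)}\in B_{X^*}.$$
By the strong law of large numbers, $u_\eta(x)=c$ for every $\eta$. Also $u_\eta(x_\zeta)=0$ whenever $\zeta\le\eta$.

Let $\delta$ be given by $(*)$. The names $\dot f_{\alpha(\eta,i)}$ and the enumerated sets $P_{\alpha(\eta,i)}$, for $\eta<\delta$, form a family that belongs to $M$. Hence $(u_\eta)_{\eta<\delta}\in M[G]$. The vector $x/c$ satisfies $u_\eta(x/c)=1$ for all $\eta<\delta$. By elementarity, some vector in $X\cap M[G]$, say $x_\zeta$, does the same. Then $x_\zeta$ equals $1$ on the closure of $\{u_\eta:\eta<\delta\}$ and $0$ on the closure of $\{u_\eta:\eta\ge\zeta\}$. This contradicts $(*)$. \qed

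\section{Proof of Theorem \ref{t2}}

We may assume that $\kappa$ is the least $\w$-Erd\H os cardinal. We need three known facts.
\begin{itemize}
\item \cite{SW} A Banach space with a dense non-barrelled subspace has a separable quotient.
\item \cite{HJ}, see also \cite{ADK}. If $X^*$ contains an infinite unconditional basic sequence, then $X$ has a separable quotient.
\item \cite{B,DJK} The cardinal $\kappa$ is inaccessible, and every structure $(V_\kappa,\in,F)$ has an infinite set $H$ of good indiscernibles consisting of inaccessible cardinals. In particular, any two increasing tuples from $H$ of equal length satisfy the same formulas with ordinal parameters smaller than all entries of both tuples.
\end{itemize}
Let $X$ be an infinite-dimensional Banach space in the extension $V[G]$.

\smallskip
(I) Suppose that $X$ has density less than $\kappa$. Here we use a sampling argument, for which we claim no novelty; compare \cite{O} and \cite{KK}. By Dvoretzky's theorem, for each $n$ there are $u_{n,i}\in X^*$, $i\le16^n$, with
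$$\|a\|_{\ell_2}\le\Big\|\sum_ia_iu_{n,i}\Big\|\le2\|a\|_{\ell_2}\qquad\text{for all scalars }(a_i).$$
Thus $\sum_iu_{n,i}(x)^2\le4\|x\|^2$. Choose $g_n$ independently and uniformly among the $u_{n,i}$. Then $\mathbb E|g_n(x)|\le2\cdot4^{-n}\|x\|$, so $\sum_n2^n|g_n(x)|<\infty$ almost surely for each fixed $x$.

In $V[G]$, fewer than $\kappa$ null sets cannot cover the underlying probability space. Hence one choice of $(g_n)$ works for all $x$ in a dense set. The norm-unbounded sequence $(2^ng_n)$ is pointwise bounded on the span of this set, which is therefore not barrelled. So $X$ has a separable quotient.

\smallskip
(II) If $X$ contains $\ell_1$, then $X^*$ maps onto $\ell_\infty$. Lifting an $\ell_1$-sequence, we see that $X^*$ contains $\ell_1$. Again $X$ has a separable quotient.

\smallskip
(III) In the remaining case Theorem~\ref{t3} applies to every $\vartheta<\kappa$ that is inaccessible in $V$. Let $(g^\vartheta_\alpha)_{\alpha<\vartheta}$ be the resulting sequences. For each finite $a\subset\kappa$, choose a countable set $D_a\subset B_X$ that norms the finite-dimensional space spanned by the $g_\alpha^\vartheta$ with $\alpha,\vartheta\in a$.

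For every such $a$ and $\vartheta$, the functional $g_\alpha^\vartheta$ vanishes on $D_a$ for all large $\alpha<\vartheta$. By the countable chain condition, there is a function $F\in V$ with $F(a,\vartheta)<\vartheta$ such that
$$g^\vartheta_\alpha\text{ vanishes on }D_a\quad\text{whenever}\quad F(a,\vartheta)\le\alpha<\vartheta.$$
In $V$, take good indiscernibles $\alpha_0<\vartheta_0<\alpha_1<\vartheta_1<\cdots$ for $(V_\kappa,\in,F)$, all inaccessible, and put $g_m=g^{\vartheta_m}_{\alpha_m}$.

Let $I\subset\w$ be finite, let $a=\{\alpha_n,\vartheta_n:n\in I\}$, and let $m\notin I$. We have $\xi=F(a,\alpha_m)<\alpha_m$. Regard $\xi$ and the elements of $a$ below $\alpha_m$ as parameters. By indiscernibility, $F(a,\vartheta_m)=\xi<\alpha_m$, so $g_m$ vanishes on $D_a$. Since $D_a$ norms the span of $\{g_n:n\in I\}$, it follows that
$$\Big\|\sum_{n\in I}c_ng_n\Big\|\le\Big\|\sum_nc_ng_n\Big\|$$
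for every finitely supported sequence of scalars $(c_n)$. Thus $(g_n)$ is an unconditional basic sequence in $X^*$, and $X$ has a separable quotient. \qed

\end{document}
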